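\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\II}{\mathcal I}
\newcommand{\JJ}{\mathcal J}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\ch}{\mathrm{ch}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Complete intersection conditions by normal bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the degree of a smooth complex projective variety is at least the product of the Harder-Narasimhan slopes of its normal bundle and that, in dimension at least two, equality holds exactly for complete intersections. We also prove that a smooth variety of dimension at least two whose normal bundle is a direct sum of line bundles is a complete intersection, whatever its codimension. For curves the latter statement is false in every codimension at least two.
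\end{abstract}

\maketitle

\section*{Introduction}

A projective variety is a (strict) complete intersection if its homogeneous ideal is generated by a regular sequence. In \cite{BCOS}, Bertone, Cioffi, Orth and Seiler detect this property from a marked basis of the ideal, and deduce that the complete intersections form an open subset of every Hilbert scheme with non-constant Hilbert polynomial. They also recall that this subset need not be closed. In this paper we look for conditions that detect complete intersections when no equations are known, using only the first infinitesimal neighbourhood of the variety.

The normal bundle of a complete intersection of type $(a_1,\dots,a_c)$ is $\OO(a_1)\oplus\dots\oplus\OO(a_c)$. It is a classical problem whether, conversely, a smooth variety $X\subset\PP^n$ whose normal bundle is a direct sum of line bundles has to be a complete intersection.

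The known positive answers concern small codimension $c$. The criterion of Faltings \cite{Fa} settles the case in which $c\le n/2$ and the summands are twists of $\OO_X$. Arbitrary summands were treated by Schneider for $c<n/2$ (see \cite{Ba}), by Basili and Peskine for surfaces in $\PP^4$ \cite{BP}, and by B\u adescu for $c=n/2\ge3$, when $X$ is simply connected and $\OO_X(1)$ is not divisible \cite{Ba}. This is the range of the theorems of Barth-Lefschetz type. For curves in $\PP^3$ with normal bundle $\OO(a)\oplus\OO(b)$, a positive answer is a conjecture attributed to Hartshorne (see \cite{El}).

We solve the problem in characteristic zero, for every dimension and codimension. The answer is positive as soon as $\dim X\ge2$, and it is negative for curves in every $\PP^n$ with $n\geq 3$. Moreover, the splitting can be replaced by a single numerical condition. The paper proceeds as follows.

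To every smooth variety $X$ of codimension $c$ we attach $c$ rational numbers $a_1\le\dots\le a_c$, the normalized Harder-Narasimhan slopes of its normal bundle (see Section~\ref{sec:prel}). For a complete intersection they are the degrees of the equations. In general they satisfy a B\'ezout inequality in the reverse direction,
\[
\deg X\ \ge\ a_1a_2\cdots a_c
\]
(see Theorem~\ref{th:bound}). The proof counts sections on infinitesimal neighbourhoods, following an idea of Hartshorne \cite[Section~6]{Ha68}.

Our main result is that, if $\dim X\ge 2$, then $X$ is a complete intersection if and only if equality holds, and if and only if its normal bundle is a direct sum of line bundles (see Theorem~\ref{th:main}). Two arguments take the place of the theorems of Barth-Lefschetz type. First, we differentiate formal sections to show that the normal bundle is an iterated extension of twists of $\OO_X$ (see Section~\ref{sec:formal}). Then we construct the equations one at a time. At each step, the formal functions along $X$ that are not polynomial are too few to exist over a Cohen-Macaulay ring (see Proposition~\ref{prop:equations}). As consequences, we obtain a criterion in terms of the normal module of a prime ideal (see Corollary~\ref{cor:module}) and a description of the complete intersection locus among smooth varieties (see Corollary~\ref{cor:locus}).

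Finally, we construct smooth connected curves with normal bundle $\bigoplus\OO(a_i)$ that are not complete intersections. In $\PP^3$ they exist for all $a_1,a_2\ge3$ (see Theorem~\ref{th:curves}). This last construction is elementary, and we cannot exclude that it has been noticed before.

\section{Preliminaries on slopes and normal bundles}\label{sec:prel}

We work over $\CC$. By the Lefschetz principle, the main results hold over every algebraically closed field of characteristic zero. Let $R:=\CC[x_0,\dots,x_n]$. A \emph{variety} is an integral closed subscheme $X\subset\PP^n$ of dimension $m\ge1$ and codimension $c\ge1$. We denote by $d$ its degree, by $H$ its hyperplane class, by $\II_X$ its ideal sheaf and by $I_X\subset R$ its saturated ideal. If $X$ is smooth, $N=N_X$ is its normal bundle, so that $\II_X^k/\II_X^{k+1}=\Sym^kN^*$.

The \emph{slope} of a torsion-free sheaf $F$ on a smooth variety $X$ is
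\[
\mu(F):=\frac{c_1(F)\cdot H^{m-1}}{d\cdot\rk F},
\]
so that $\mu(\OO_X(a))=a$. Stability always refers to $\mu$. We use \cite{HL} as a general reference.

\begin{definition}
The \emph{normal slopes} $a_1\le\dots\le a_c$ of a smooth variety $X$ are the slopes of the quotients of the Harder-Narasimhan filtration of $N$, each repeated as many times as the rank of the quotient. If $m\ge2$, we set
\[
\delta(X):=d\,(a_1^2+\dots+a_c^2)-2\,\ch_2(N)\cdot H^{m-2}.
\]
\end{definition}

Since $N(-1)$ is globally generated, we have $a_1\ge1$. If $X$ is a complete intersection of type $(a_1,\dots,a_c)$, then these are its normal slopes, $d=a_1\cdots a_c$ and $\delta(X)=0$.

The next two lemmas reduce our statements to curves and surfaces.

\begin{lemma}\label{lem:section}
Let $X$ be smooth with $m\ge2$, and let $X'$ be its intersection with a general hypersurface of degree $e\gg0$. The Harder-Narasimhan filtration of $N_X$ restricts to that of $N_X|_{X'}$, with the same slopes. The smooth variety $X'$ has degree $de$ and normal slopes $a_1,\dots,a_c,e$. If $m\ge3$, then $\delta(X')=e\,\delta(X)$.
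\end{lemma}

\begin{proof}
The first assertion is the restriction theorem of Mehta and Ramanathan \cite[Theorem~7.2.1]{HL}, applied to the quotients of the filtration. The others follow from $N_{X'}=N_X|_{X'}\oplus\OO_{X'}(e)$.
\end{proof}

\begin{lemma}\label{lem:lift}
Let $X$ be a possibly singular variety with $m\ge2$, and let $G\notin I_X$ be a form of degree $e>0$. If the scheme $Y=X\cap V(G)$ is a complete intersection, then so is $X$.
\end{lemma}

\begin{proof}
We recall the standard argument. Let $\JJ$ be the ideal sheaf of $Y$ in $V(G)$. There are exact sequences
\[
0\to\OO_{\PP^n}(-e)\to\II_Y\to\JJ\to0,\qquad 0\to\II_X(-e)\to\II_X\to\JJ\to0 .
\]
Since $H^1_*(\II_Y)=0$ and $n\ge3$, the first one gives $H^1_*(\JJ)=0$. By the second one, multiplication by $G$ is surjective on $H^1_*(\II_X)$. This module vanishes in negative degrees, hence it is zero, and so $I_Y=I_X+(G)$. Thus the quotient of $R/I_X$ by the non-zero divisor $G$ is a complete intersection ring, and the same holds for $R/I_X$ by \cite[Theorems~2.3.3 and~2.3.4]{BH}.
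\end{proof}

For $\kappa\in\mathbb N^c$ we write $|\kappa|:=\sum\kappa_i$ and $\kappa\cdot a:=\sum\kappa_ia_i$. Comparison with an integral gives, for every integer $p\ge0$ and for $j\to\infty$,
\begin{equation}\label{eq:count}
\sum_{\kappa\cdot a\le j}\frac{(j-\kappa\cdot a)^p}{p!}=\frac{j^{c+p}}{(c+p)!\;a_1\cdots a_c}+O(j^{c+p-1}).
\end{equation}

\begin{remark}\label{rem:sym}
Suppose that $N^*$ has a filtration by subbundles that refines its Harder-Narasimhan filtration, with semistable quotients $V_1,V_2,\dots$ of non-increasing slopes. Then $\Sym^kN^*$ has a filtration with quotients $\bigotimes_l\Sym^{k_l}V_l$, where $\sum k_l=k$. The slopes of these quotients, repeated according to the ranks, are the numbers $-\kappa\cdot a$ with $|\kappa|=k$.
\end{remark}

On a smooth curve of degree $d$, tensor products and symmetric powers of semistable bundles are semistable \cite[Theorem~3.1.4]{HL}. A semistable bundle $W$ on such a curve satisfies
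\begin{equation}\label{eq:h0curve}
h^0(W)=0\ \text{ if }\mu(W)<0,\qquad h^0(W)\le \rk W\cdot(d\,\mu(W)+1)\ \text{ if }\mu(W)\ge0.
\end{equation}
The second bound follows from the first one by subtracting $\lfloor d\mu(W)\rfloor+1$ points.

\section{A lower bound for the degree}\label{sec:bound}

Let $X$ be smooth. Filtering $R_j$ by the order of vanishing along $X$, we obtain
\begin{equation}\label{eq:filter}
\binom{n+j}{n}\le\sum_{k\ge0}h^0\bigl(X,(\Sym^kN^*)(j)\bigr).
\end{equation}

\begin{theorem}\label{th:bound}
Every smooth variety satisfies $d\ge a_1\cdots a_c$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:section} we may assume that $X$ is a curve, so that $n=c+1$. From \eqref{eq:filter}, Remark~\ref{rem:sym}, \eqref{eq:h0curve} and \eqref{eq:count} we get
\[
\binom{n+j}{n}\le\sum_{\kappa\cdot a\le j}\bigl(d\,(j-\kappa\cdot a)+1\bigr)=\frac{d}{a_1\cdots a_c}\cdot\frac{j^n}{n!}+O(j^{n-1}).
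\]
We conclude by letting $j$ tend to infinity.
\end{proof}

\begin{example}
The twisted cubic, the Veronese surface in $\PP^5$ and the Grassmannian $\mathrm{Gr}(2,5)\subset\PP^9$ have semistable normal bundles. For them, Theorem~\ref{th:bound} reads $3\ge(5/3)^2$, $4\ge(3/2)^3$ and $5\ge(5/3)^3$, respectively.
\end{example}

On a surface, the same count also detects the second Chern character.

\begin{proposition}\label{prop:defect}
If $X$ is smooth, $m\ge2$ and $\delta(X)>0$, then $d>a_1\cdots a_c$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:section} we may assume that $X$ is a surface, so that $n=c+2$. We denote by $C$ constants that do not depend on $k$ or on $j\geq 1$.

Let $\Gamma\subset X$ be a curve cut by a hypersurface of degree $e$ as in Lemma~\ref{lem:section}. Every vector bundle $F$ on $X$ satisfies $h^0(F)\le\sum_{l\ge0}h^0(F(-le)|_\Gamma)$. We apply Remark~\ref{rem:sym} and \eqref{eq:h0curve} on $\Gamma$, which has degree $de$. Since $\sum_{0\le l\le s/e}de\,(s-le)\le ds^2/2+des$ for $s\geq 0$, we find
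\begin{equation}\label{eq:allk}
h^0\bigl((\Sym^kN^*)(j)\bigr)\le\sum_{|\kappa|=k,\ \kappa\cdot a\le j}\Bigl(\frac d2\,(j-\kappa\cdot a)^2+Cj\Bigr).
\end{equation}

We now improve this bound for small $k$. Choose an integer $t\ge a_c$ such that $E:=N^*(t)$ is globally generated. By the vanishing theorem of Griffiths \cite[Section~7.3.A]{La}, the bundle $\omega_X\otimes\Sym^kE\otimes\det E\otimes L$ has no higher cohomology if $L$ is an ample line bundle. Hence, for $j\gg0$ and every $k\le j/(2t)$, the left side of \eqref{eq:allk} is an Euler characteristic. If $\alpha_1,\dots,\alpha_c$ are the Chern roots of $N$, Riemann-Roch gives
\[
h^0\bigl((\Sym^kN^*)(j)\bigr)\le\sum_{|\kappa|=k}\Bigl(\frac12\,(jH-\kappa\cdot\alpha)^2+Cj\Bigr).
\]
By symmetry, $\sum_{|\kappa|=k}H\cdot(\kappa\cdot\alpha)=d\sum_{|\kappa|=k}\kappa\cdot a$. For the quadratic terms we use the identity
\[
\sum_{|\kappa|=k}(\kappa\cdot z)^2=\binom{k+c-1}{c+1}\Bigl(\sum_i z_i\Bigr)^2+\binom{k+c}{c+1}\sum_i z_i^2
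\]
for $z=\alpha$ and for $z=a$. We have $(\sum\alpha_i)^2\le d\,(\sum a_i)^2$ by the Hodge index theorem, and $\sum\alpha_i^2=d\sum a_i^2-\delta(X)$. Therefore, for $k\le j/(2t)$, we can subtract $\frac12\binom{k+c}{c+1}\delta(X)$ from the right side of \eqref{eq:allk}.

We insert these bounds in \eqref{eq:filter} and compare the coefficients of $j^n/n!$ by means of \eqref{eq:count}. The result is
\[
1\le\frac{d}{a_1\cdots a_c}-\frac{\delta(X)}{2\,(2t)^{n}}.\qedhere
\]
\end{proof}

\section{Bundles of constant curvature and formal sections}\label{sec:formal}

In this section $X$ is a smooth surface, with Hilbert polynomial $P$. We use the analytic topology and GAGA freely. Let $\Theta$ be the curvature form of the Fubini-Study metric on $\OO_X(1)$.

\begin{definition}
A vector bundle $W$ on $X$ has \emph{constant curvature} $s\in\mathbb Q$ if it carries a Hermitian metric with curvature $s\,\Theta\otimes\mathrm{Id}_W$.
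\end{definition}

This property is preserved by duals, tensor products and symmetric powers. Such a bundle is Hermite-Einstein, hence semistable of slope $s$, on $X$ and on every smooth curve in $X$ \cite[Chapter~V]{Ko}.

\begin{lemma}\label{lem:cohomology}
There is a constant $C$, depending only on $X$, such that every bundle $W$ of constant curvature $s$ satisfies:
\begin{itemize}
\item[(i)] $H^0(W)=H^1(W)=0$, if $s<0$;
\item[(ii)] $h^0(W)-h^1(W)\ge\rk W\cdot(P(s)-C)$, if $s\ge0$.
\end{itemize}
\end{lemma}

\begin{proof}
If $s<0$, then $W^*$ is Nakano positive, and (i) follows from the Nakano vanishing theorem and Serre duality.

For (ii), we have $\ch(W)=\rk W\cdot e^{sH}$, hence $\chi(W)=\rk W\cdot P(s)$. It remains to bound $h^2(W)$. Fix an inclusion $\omega_X\subset\OO_X(t)$ with $t\ge0$ and a smooth hyperplane section $\Gamma$. By Serre duality and \eqref{eq:h0curve},
\[
h^2(W)\le h^0(W^*(t))\le\sum_{l\ge0}h^0\bigl(W^*(t-l)|_\Gamma\bigr)\le\rk W\cdot(t+1)(dt+1).\qedhere
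\]
\end{proof}

\begin{lemma}\label{lem:bogomolov}
We have $\delta(X)\ge0$. If $\delta(X)=0$, then the Harder-Narasimhan filtration of $N^*$ has a refinement by subbundles whose quotients are stable bundles of constant curvature, with non-increasing slopes.
\end{lemma}

\begin{proof}
Refine the Harder-Narasimhan filtration of $N^*$ so that the quotients are torsion-free and stable, with non-increasing slopes. Let $V$ be one of them, of rank $r$ and slope $-b$. Then
\[
2\,\ch_2(V)\le2\,\ch_2(V^{**})\le\frac{c_1(V)^2}{r}\le r\,b^2d .
\]
The first difference is twice the length of $V^{**}/V$. The second inequality is Bogomolov's \cite[Theorem~3.4.1]{HL}, and the third one is the Hodge index theorem. Summing over all the quotients gives $\delta(X)\ge0$.

If $\delta(X)=0$, all these inequalities are equalities. So every $V$ is locally free, and $c_1(V)=-rbH$ in $H^2(X,\mathbb R)$. By Donaldson's theorem \cite{Do}, the stable bundle $V$ has a Hermite-Einstein metric. Equality in Bogomolov's inequality means that its curvature is of the form $\eta\otimes\mathrm{Id}_V$ \cite[Theorem~IV.4.7]{Ko}. The form $\eta$ is cohomologous to $-b\,\Theta$. By the $\partial\bar\partial$-lemma, it becomes equal to $-b\,\Theta$ after the metric is multiplied by a positive function.
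\end{proof}

We now extend a bundle $V$ of constant curvature $s$ to the infinitesimal neighbourhoods $X_k:=(X,\OO_{\PP^n}/\II_X^k)$. Take an open cover $\{U_\alpha\}$ of $X$ whose non-empty finite intersections are contractible, and linear forms $\ell_\alpha$ without zeros on $U_\alpha$. On $U_\alpha$, the metric of $V$ becomes flat when it is divided by $(|\ell_\alpha|^2/\|x\|^2)^s$. Hence $V|_{U_\alpha}$ has a holomorphic frame with Gram matrix $(|\ell_\alpha|^2/\|x\|^2)^s\,\mathrm{Id}$. A holomorphic unitary matrix is constant, so the transition matrices of these frames are
\begin{equation}\label{eq:cocycle}
g_{\alpha\beta}=c_{\alpha\beta}\,(\ell_\beta/\ell_\alpha)^s ,
\end{equation}
where $c_{\alpha\beta}$ is a constant matrix and a branch of $\log(\ell_\beta/\ell_\alpha)$ has been chosen.

These branches extend uniquely to $X_k$, and then so does the right side of \eqref{eq:cocycle}. The product $g_{\alpha\beta}g_{\beta\gamma}g_{\gamma\alpha}$ of the extended matrices is constant, and it is the identity on $X$. So \eqref{eq:cocycle} defines compatible bundles $V_{(k)}$ on the schemes $X_k$. We call
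\[
\widehat H(V,j):=\varprojlim_k H^0\bigl(X_k,V_{(k)}(j)\bigr)
\]
the space of \emph{formal sections} of $V(j)$. For $V=\OO_X$ we use the trivial cocycle.

A formal section of $V(j)$ is a collection $f=(f_\alpha)$ of vectors of formal functions such that $f_\alpha=c_{\alpha\beta}(\ell_\beta/\ell_\alpha)^{s+j}f_\beta$. We regard $f_\alpha$ as homogeneous of degree zero in $x_0,\dots,x_n$ and set
\[
(D_if)_\alpha:=\ell_\alpha\frac{\partial f_\alpha}{\partial x_i}+(s+j)\frac{\partial\ell_\alpha}{\partial x_i}\,f_\alpha=\ell_\alpha^{\,1-s-j}\,\frac{\partial}{\partial x_i}\bigl(\ell_\alpha^{\,s+j}f_\alpha\bigr).
\]
Since the matrices $c_{\alpha\beta}$ are constant, this defines maps $D_i\colon\widehat H(V,j)\to\widehat H(V,j-1)$. Euler's formula gives
\begin{equation}\label{eq:euler}
\sum_{i=0}^nx_i\,D_if=(s+j)\,f .
\end{equation}

The first item of the next result is a known fact on formal functions (see \cite{HM}). We prove it together with the second one.

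\begin{proposition}\label{prop:formal}
Assume $\delta(X)=0$.
\begin{itemize}
\item[(i)] The natural map $R_j\to\widehat H(\OO_X,j)$ is bijective for every $j$.
\item[(ii)] Every stable bundle of constant curvature on $X$ is isomorphic to $\OO_X(s)$ for some integer $s$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $V$ have constant curvature $s$, and consider the exact sequences
\begin{equation}\label{eq:thick}
0\to V(j)\otimes\Sym^kN^*\to V_{(k+1)}(j)\to V_{(k)}(j)\to0 .
\end{equation}
By Lemma~\ref{lem:bogomolov} and Remark~\ref{rem:sym}, the term on the left is filtered by bundles of constant curvatures $s+j-\kappa\cdot a$ with $|\kappa|=k$. By Lemma~\ref{lem:cohomology}(i), its $H^0$ and $H^1$ vanish for $k>s+j$. So the inverse system that defines $\widehat H(V,j)$ stabilizes, and $\widehat H(V,j)=0$ for $s+j<0$.

We prove (i). Injectivity is clear, and for surjectivity we use induction on $j\ge0$. If $f\in\widehat H(\OO_X,j)$, then every $D_if$ belongs to $R_{j-1}$. For $j=0$ this means that $f$ is constant. For $j>0$ we get $f\in R_j$ from \eqref{eq:euler}.

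We prove (ii). For a filtered bundle on a surface, the number $h^0-h^1=\chi-h^2$ is at least the sum of the same numbers for the quotients. Hence \eqref{eq:thick} and Lemma~\ref{lem:cohomology} give
\begin{align*}
\dim\widehat H(V,j)&\ge\sum_{k\ge0}(h^0-h^1)\bigl(V(j)\otimes\Sym^kN^*\bigr)\\
&\ge\rk V\sum_{\kappa\cdot a\le s+j}\bigl(P(s+j-\kappa\cdot a)-C\bigr).
\end{align*}
By \eqref{eq:count}, this is positive for $j\gg0$. So there is a least integer $j$ for which $\widehat H(V,j)$ contains some $f\ne0$. Then $D_if=0$ for all $i$. By \eqref{eq:euler} we have $s+j=0$, and consequently every $f_\alpha$ is constant. Since $X$ is connected, $f$ restricts to a nowhere vanishing section of $V(j)$, which has slope zero. If $V$ is stable, this forces $V(j)\cong\OO_X$.
\end{proof}

\section{Complete intersection conditions by normal bundles}\label{sec:CI}

We can now construct the equations of a surface with $\delta(X)=0$.

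\begin{proposition}\label{prop:equations}
A smooth surface $X\subset\PP^n$ with $\delta(X)=0$ is a complete intersection.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:bogomolov} and Proposition~\ref{prop:formal}(ii), the normal slopes $1\le a_1\le\dots\le a_c$ are integers, and there are subbundles
\[
0=E_0\subset E_1\subset\dots\subset E_c=N^*,\qquad E_i/E_{i-1}\cong\OO_X(-a_i).
\]
By the vanishing theorems of Kodaira and Serre, $H^1(\OO_X(t))=0$ for $t<0$ and for $t\gg0$.

Suppose that $F_1,\dots,F_i\in I_X$ are forms of degrees $a_1,\dots,a_i$ whose differentials span $E_i$ at every point of $X$. The scheme $T_i:=V(F_1,\dots,F_i)$ is then smooth along $X$. If $\JJ_i$ is the ideal sheaf of $X$ in $T_i$, the bundle $\JJ_i^k/\JJ_i^{k+1}=\Sym^k(N^*/E_i)$ is filtered by the line bundles
\begin{equation}\label{eq:pieces}
\OO_X(-\kappa_{i+1}a_{i+1}-\dots-\kappa_ca_c),\qquad\kappa_{i+1}+\dots+\kappa_c=k.
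\end{equation}
We set
\[
A_i:=R/(F_1,\dots,F_i),\qquad B_i:=\bigoplus_j\ \varprojlim_kH^0\bigl((\OO_{T_i}/\JJ_i^k)(j)\bigr).
\]
For each $j$ the inverse system stabilizes, by \eqref{eq:pieces}. The ring $B_i$ is a domain, because the product of two non-zero leading forms along $X$ is non-zero.

We prove by induction on $i=0,\dots,c$ that there are such forms $F_1,\dots,F_i$ with the following further property:
\begin{center}
\emph{$F_1,\dots,F_i$ is a regular sequence and $A_i\to B_i$ is an isomorphism.}
\end{center}
For $i=0$ this is Proposition~\ref{prop:formal}(i). For $i=c$ we have $B_c=\bigoplus_jH^0(\OO_X(j))$, so the property gives $I_X=(F_1,\dots,F_c)$, as required. Assume that it holds for some $i<c$, and write $b:=a_{i+1}$.

\smallskip
\emph{Step 1: the next equation.} The subbundle $E_{i+1}/E_i$ gives a nowhere vanishing section of $(\JJ_i/\JJ_i^2)(b)$. For $k\ge2$, the obstruction to lifting a section from $(\JJ_i/\JJ_i^k)(b)$ to $(\JJ_i/\JJ_i^{k+1})(b)$ lies in $H^1((\JJ_i^k/\JJ_i^{k+1})(b))$. This group vanishes, because by \eqref{eq:pieces} the bundle is filtered by twists $\OO_X(t)$ with $t\le b-kb<0$. So our section lifts to an element of degree $b$ of $B_i=A_i$. Let $F_{i+1}\in I_X$ represent it. The differentials of $F_1,\dots,F_{i+1}$ span $E_{i+1}$. These forms are a regular sequence, because $F_{i+1}$ is non-zero in the domain $A_i$.

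\smallskip
\emph{Step 2: the cokernel of $A_{i+1}\to B_{i+1}$ is small.} Locally along $X$, the form $F_{i+1}$ is one of a set of coordinates that generate $\JJ_i$. So multiplication by $F_{i+1}$ gives exact sequences
\[
0\to(\OO_{T_i}/\JJ_i^{k-1})(j-b)\to(\OO_{T_i}/\JJ_i^{k})(j)\to(\OO_{T_{i+1}}/\JJ_{i+1}^{k})(j)\to0 .
\]
Take cohomology with $k\gg j$. We see that $A_{i+1}=B_i/F_{i+1}B_i$ is a subring of $B_{i+1}$, and that the quotient $Q:=B_{i+1}/A_{i+1}$ satisfies
\begin{align*}
\dim Q_j&\le h^1\bigl((\OO_{T_i}/\JJ_i^{k-1})(j-b)\bigr)\\
&\le\sum_{\kappa_{i+1},\dots,\kappa_c\ge0}h^1\bigl(\OO_X(j-b-\kappa_{i+1}a_{i+1}-\dots-\kappa_ca_c)\bigr).
\end{align*}
Only finitely many twists of $\OO_X$ have non-zero $H^1$, and each of them occurs $O(j^{c-i-1})$ times in this sum. Hence $\dim Q_j=O(j^{c-i-1})$.

\smallskip
\emph{Step 3: the cokernel is zero.} Let $f\in B_{i+1}$ be homogeneous, and suppose that the ideal $\mathfrak a:=\{g\in A_{i+1}: gf\in A_{i+1}\}$ is proper. A shift of $A_{i+1}/\mathfrak a$ embeds in $Q$, so by Step~2 its Krull dimension is at most $c-i$. On the other hand, $A_{i+1}$ is Cohen-Macaulay of dimension $n-i=c-i+2$. Therefore $\mathfrak a$ contains a regular sequence $g_1,g_2$. From the equality $g_2\,(g_1f)=g_1\,(g_2f)$ in $A_{i+1}$ we obtain $g_1f=g_1u$ for some $u\in A_{i+1}$. Since $B_{i+1}$ is a domain, $f=u$, which is a contradiction. Thus $A_{i+1}=B_{i+1}$.
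\end{proof}

To treat arbitrary line bundles as summands we need one more observation. The idea of lifting a Chern class to $H^1(\Omega_{\PP^n}|_X)$ comes from \cite{EGPS}; see also \cite{BP,Ba}.

\begin{lemma}\label{lem:summand}
Let $X$ be smooth with $m\ge2$. If a line bundle $L$ is a direct summand of $N^*$, then $c_1(L)$ is a rational multiple of $H$ in $H^2(X,\mathbb Q)$.
\end{lemma}

\begin{proof}
Write $N^*=L\oplus M$ and $\II=\II_X$, so that $\II^2/\II^3=(L\cdot N^*)\oplus\Sym^2M$. On an affine cover, choose functions $y_\alpha\in\II$ whose classes generate $L$. By this decomposition, on each overlap there is a unique unit $g_{\alpha\beta}$ of $\OO_{\PP^n}/\II^2$ such that
\[
y_\alpha-g_{\alpha\beta}\,y_\beta\in\Sym^2M\subset\II/\II^3 .
\]
Uniqueness implies $g_{\alpha\beta}g_{\beta\gamma}=g_{\alpha\gamma}$. Hence $L$ extends to $(X,\OO_{\PP^n}/\II^2)$, and the cocycle $d\log g_{\alpha\beta}$ shows that $c_1(L)$ lies in the image of $H^1(\Omega_{\PP^n}|_X)\to H^1(\Omega_X)$. Since $H^1(\OO_X(-1))=0$, the Euler sequence shows that $H^1(\Omega_{\PP^n}|_X)$ is spanned by the hyperplane class. So $c_1(L)$ is a multiple of $H$ in $H^1(\Omega_X)\subset H^2(X,\CC)$. The factor is rational because both classes are rational.
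\end{proof}

\begin{theorem}\label{th:main}
Let $X\subset\PP^n$ be a smooth variety of dimension at least two and of any codimension $c$, with normal slopes $a_1,\dots,a_c$. The following conditions are equivalent:
\begin{itemize}
\item[(i)] $X$ is a complete intersection.
\item[(ii)] $N_X$ is a direct sum of line bundles.
\item[(iii)] $N_X$ has a filtration whose quotients are line bundles numerically equivalent to rational multiples of $H$.
\item[(iv)] $\deg X=a_1\cdots a_c$.
\item[(v)] $\delta(X)=0$.
\end{itemize}
\end{theorem}

\begin{proof}
Condition (i) implies (ii) and (iv), and (ii) implies (iii) by Lemma~\ref{lem:summand}. By Lemmas~\ref{lem:section} and~\ref{lem:bogomolov} we always have $\delta(X)\ge0$. So (iv) implies (v) by Proposition~\ref{prop:defect}.

Assume (iii), with quotients numerically equivalent to $b_1H,\dots,b_cH$. Then $2\,\ch_2(N)\cdot H^{m-2}=d\sum b_i^2$. A subsheaf $F\subset N$ of rank $r$ inherits a filtration, which shows that $r\mu(F)$ is at most the sum of the $r$ largest $b_i$. Hence the Harder-Narasimhan polygon of $N$ lies on or below the concave polygon with slopes $b_i$, and it has the same endpoints. In other words, $(b_i)$ majorizes $(a_i)$. By convexity $\sum a_i^2\le\sum b_i^2$, that is, $\delta(X)\le0$. This proves (v).

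Assume (v). By Lemma~\ref{lem:section}, after $m-2$ general hypersurface sections we obtain a smooth surface with $\delta=0$. It is a complete intersection by Proposition~\ref{prop:equations}, and then so is $X$ by Lemma~\ref{lem:lift}.
\end{proof}

By a theorem of Ferrand and Vasconcelos, a homogeneous ideal $I\subset R$ is a complete intersection if the conormal module $I/I^2$ is free over $R/I$ (see \cite[Theorem~2.2.8]{BH}). We can now replace the conormal module by its dual, with no assumption on the depth of $R/I$.

\begin{corollary}\label{cor:module}
Let $I\subset R$ be a non-zero homogeneous prime ideal such that $A=R/I$ has dimension at least three and is regular in codimension two. If $\mathrm{Hom}_A(I/I^2,A)$ is a free $A$-module, then $I$ is generated by a regular sequence. More generally, it is enough that the normal bundle of the smooth locus of $X=\mathrm{Proj}\,A$ is a direct sum of line bundles.
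\end{corollary}

\begin{proof}
We cut $X$ with $m-2$ general hyperplanes. By Bertini's theorem all the sections are integral, and the last one is a smooth surface $S$ contained in the smooth locus of $X$. Its normal bundle is $N_X|_S\oplus\OO_S(1)^{m-2}$. We conclude by Theorem~\ref{th:main} and Lemma~\ref{lem:lift}.
\end{proof}

Next we come back to the complete intersection locus studied in \cite{BCOS}.

\begin{corollary}\label{cor:locus}
Consider a Hilbert scheme of subschemes of $\PP^n$ of dimension at least two and degree $d$.
\begin{itemize}
\item[(i)] Among the smooth varieties, the product of the normal slopes is at most $d$, and the complete intersection locus is the locus where it equals $d$.
\item[(ii)] A smooth flat limit $X$ of complete intersections of type $(d_1,\dots,d_c)$ is a complete intersection if and only if its normal slopes are $d_1,\dots,d_c$. When $d_1=\dots=d_c$, this happens if and only if $N_X$ is semistable.
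\end{itemize}
\end{corollary}

\begin{proof}
Item (i) follows from Theorems~\ref{th:bound} and~\ref{th:main}. In (ii), $X$ is connected of degree $d_1\cdots d_c$, so the condition on the slopes is sufficient by (i). Conversely, let $X$ be a complete intersection of type $(a_1,\dots,a_c)$. The map $\bigoplus R_{a_i}\to H^0(N_X)$ is surjective, so the complete intersections of this type fill a neighbourhood of $X$ in the Hilbert scheme. Thus the two types coincide. For the last assertion, the sum of the normal slopes is constant in a smooth family, hence it equals $\sum d_i$.
\end{proof}

\begin{remark}
Peskine asked whether, in characteristic zero, a smooth limit of complete intersection curves in $\PP^3$ is a complete intersection (see \cite{EH}). In positive characteristic the answer is negative \cite{Ku}. Corollary~\ref{cor:locus} turns the analogous question in higher dimension into a question on the stability of a normal bundle. It does not settle either question.
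\end{remark}

\section{Construction of curves with split normal bundle}\label{sec:curves}

On a curve, $H^1(\OO(t))$ is non-zero for $t\ll0$, and the proof of Proposition~\ref{prop:equations} breaks down. The splitting criterion itself fails. We obtain examples by projecting special complete intersections from a point.

\begin{theorem}\label{th:curves}
Let $n\ge3$, and let $b_1,\dots,b_{n-1}$ be positive integers with $b_1,b_2\ge3$. There is a smooth connected curve $C\subset\PP^n$ with
\[
N_C\cong\OO_C(b_1)\oplus\dots\oplus\OO_C(b_{n-1}),\qquad\deg C=2\,(b_1-1)\,b_2\cdots b_{n-1}.
\]
This curve is not a complete intersection.
\end{theorem}

\begin{proof}
Take general forms $q,u,v,y,z\in R$ of degrees $2$, $b_1-2$, $b_1-1$, $b_2-3$, $b_2$, and general forms $t_i\in R_{b_i}$ for $3\le i\le n-1$. In $\PP^{n+1}$, with coordinates $x_0,\dots,x_n,w$, let $C'$ be defined by
\[
w^2-q=0,\qquad wu+v=0,\qquad w^3y+z=0,\qquad t_3=\dots=t_{n-1}=0 .
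\]
Up to a scalar, the first equation is a general member of a linear system without base points, and it does not vanish at $p=(0:\dots:0:1)$. The other equations are general members of linear systems with no base point other than $p$. By Bertini's theorem, $C'$ is a smooth complete intersection curve. So it is connected and has the stated degree.

We claim that the projection from $p$ embeds $C'$ in $\PP^n$. Two distinct points of $C'$ with the same image have the form $(x:w)$ and $(x:-w)$ with $w\ne0$. Then $u,v,y,z,t_3,\dots,t_{n-1}$ all vanish at $x$, which is impossible for $n+1$ general forms. The kernel of the differential of the projection is the line bundle $\OO(1)$ spanned by $\partial/\partial w$. It maps to the normal bundle of $C'$ by
\[
\varphi=(2w,\ u,\ 3w^2y,\ 0,\dots,0)\colon\ \OO(1)\longrightarrow\OO(2)\oplus\OO(b_1-1)\oplus\bigoplus_{i=2}^{n-1}\OO(b_i).
\]
At a point of $C'$ with $w=u=0$, the $n+1$ general forms $q,u,v,z,t_3,\dots,t_{n-1}$ would all vanish. So $(2w,u)$ has no zeros on $C'$, and the claim follows.

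Let $C\subset\PP^n$ be the image of $C'$. Then $N_C=\operatorname{coker}\varphi$. Subtracting $\frac32wy$ times the first component from the third one is an automorphism of the target of $\varphi$, which turns $\varphi$ into $(2w,u,0,\dots,0)$. The cokernel of $(2w,u)\colon\OO(1)\to\OO(2)\oplus\OO(b_1-1)$ is a line bundle, and taking determinants shows that it is $\OO(b_1)$. This gives the stated normal bundle.

Finally, $2(b_1-1)>b_1$. So the degree of $C$ exceeds the product of its normal slopes, and $C$ is not a complete intersection.
\end{proof}

\begin{example}
For $n=3$ and $b_1=b_2=3$, the curve $C'\subset\PP^4$ is given by $w^2=q$, $wu=-v$, $w^3=-z$, where $q,u,v,z$ have degrees $2,1,2,3$. Its projection is a smooth connected curve $C\subset\PP^3$ of degree $12$ and genus $13$ with $N_C\cong\OO_C(3)^2$. A complete intersection of two cubics has degree $9$.
\end{example}

\begin{remark}
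With fewer forms $t_i$, the same equations define a variety of dimension at least two. This variety meets the locus $w=u=0$, where the projection is ramified, as Theorem~\ref{th:main} requires.

The curves of Theorem~\ref{th:curves} satisfy the inequality of Theorem~\ref{th:bound} strictly. We do not know whether every smooth curve that attains equality is a complete intersection.
\end{remark}

\end{document}
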